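\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\ii}{\textup{i}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Boundaries of Siegel disks and Herman rings]{Siegel disks and Herman rings of rational maps are bounded by Jordan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Douady--Sullivan conjecture: for every rotation number, each boundary component of a Siegel disk or Herman ring of a rational map is a Jordan curve. The same holds for bounded Siegel disks of entire functions with finitely many singular values. Moreover, for an arbitrary holomorphic map, the boundary of a relatively compact Siegel disk contains a critical point if and only if the rotation number satisfies Herman's condition, and in that case it is a Jordan curve.
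\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Let $f:W\to\EC$ be holomorphic on an open set $W$, with a linearizable fixed point of multiplier $e^{2\pi\ii\theta}$, where $\theta$ is irrational. The largest domain $\Delta\subset W$ around this point on which $f$ is conformally conjugate to a rotation is its \textit{Siegel disk}. A \textit{Herman ring} is a Fatou component on which $f$ is conjugate to an irrational rotation of an annulus. Periodic disks and rings are defined by passing to an iterate. Let $\MH$ be the set of \textit{Herman numbers}, i.e., those $\theta$ for which every analytic circle diffeomorphism with rotation number $\theta$ is analytically linearizable. It contains the Diophantine numbers and is strictly contained in the set of Brjuno numbers \cite{Yoc02}.

Two conjectures have guided the study of Siegel disk boundaries of rational maps. The first, due to Douady and Sullivan \cite{Dou83}, says that $\partial\Delta$ is always a Jordan curve. The second comes from the work of Ghys \cite{Ghy84} and Herman \cite{Her85} and says that $\partial\Delta$ contains a critical point whenever $\theta\in\MH$ (see \cite{CR16}).

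For $\theta$ of bounded type, both were proved by Zhang \cite{Zha11}, after work of Douady and Herman \cite{Dou87}, Zakeri \cite{Zak99} and Shishikura on polynomials. For almost every $\theta$ they were proved for quadratic polynomials in \cite{PZ04} and for all polynomials in \cite{Zha14}. For quadratic polynomials with $\theta$ of high type, Cheraghi \cite{Che25} and Shishikura--Yang \cite{SY25} showed that $\partial\Delta$ is a Jordan curve which contains the critical point exactly when $\theta\in\MH$. The second conjecture is also known for polynomials with at most two finite critical values \cite{Her85}, \cite{CR16}. Recently, uniform a priori bounds were obtained for all neutral quadratic polynomials \cite{DL22} (see also \cite{DLL26}) and for polynomials of Zakeri type \cite{DLZ26}. The polynomial case of Theorem \ref{thm:rational} below is posed as part of Conjecture III in \cite{DLZ26}.

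For transcendental maps much less is known. Graczyk and \'Swi\c{a}tek proved that the boundary of a relatively compact Siegel disk of bounded type contains a critical point \cite{GS03}; see \cite{BF18} for some results with $\theta\in\MH$. Jordan boundaries have been obtained by surgery in particular families, for instance in \cite{Zha05}, \cite{Zak10}, \cite{CE18} and \cite{YZZ26}. Yang, Zhang and Zhang \cite{YZZ25} proved that many entire functions with bounded type Siegel disks have locally connected Julia sets. They assume that the disks are bounded by quasi-circles, and point out that no general method for controlling these boundaries is available. The aim of this paper is to control their topology by a method which needs neither a model of $f$ nor an arithmetic assumption.

\subsection{Main results}

Our main result settles both conjectures.

\begin{thm}\label{thm:rational}
Let $f$ be a rational map of degree at least two, and let $X$ be a boundary component of a Siegel disk or Herman ring of period $p$ and rotation number $\theta$. Then $X$ is a Jordan curve. It contains a critical point of $f^p$ if and only if $\theta\in\MH$.
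\end{thm}

The statement about critical points holds for every holomorphic map.

\begin{thm}\label{thm:critical}
Let $W\subset\C$ be open and let $f:W\to\EC$ be a holomorphic map with a fixed Siegel disk $\Delta\Subset W$ of rotation number $\theta$. Then $\partial\Delta$ contains a critical point of $f$ if and only if $\theta\in\MH$. If $\theta\notin\MH$, then $f$ is univalent on a Jordan domain containing $\overline\Delta$.
\end{thm}

We say that $f:W\to\EC$ is of \textit{finite type} if $f:f^{-1}(\EC\setminus S)\to\EC\setminus S$ is a covering for some finite set $S$. Rational maps, entire functions with finitely many singular values, and their iterates are of finite type.

\begin{thm}\label{thm:Jordan}
Let $f$ and $\Delta$ be as in Theorem \ref{thm:critical}. Suppose that
\begin{enumerate}
\item $\theta\in\MH$; or
\item $f$ is of finite type.
\end{enumerate}
Then $\partial\Delta$ is a Jordan curve.
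\end{thm}

\begin{cor}
A bounded Siegel disk of an entire function is a Jordan domain if its rotation number belongs to $\MH$, or if the function has finitely many singular values.
\end{cor}

Some hypothesis is needed in Theorem \ref{thm:Jordan}, since Ch\'eritat constructed a relatively compact Siegel disk bounded by a pseudo-circle \cite{Che11}. The exponential family shows that relative compactness cannot be dropped from Theorem \ref{thm:critical} (see \cite{Her85}). Our results are topological: we do not prove the quasi-circle property assumed in \cite{YZZ25}.

\subsection{Idea of the proofs}

Let $q_n$ be the closest return times of $\theta$ and put $u_n=f^{q_n}-\mathrm{id}$. The first tool (\S\ref{sec:pull}) is a bounded degree estimate for long pullbacks near $\overline\Delta$. We push forward area and the critical points along the dynamics, and pull back domains which carry little of this mass. This uses the shrinking neighborhoods of Przytycki \cite{Prz98} and Graczyk--Smirnov \cite{GS98}. Finiteness of area replaces global information on $f$, as it does in \cite{GS03}.

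In \S\ref{sec:polygon} we join the first $q_{n+1}$ points of an orbit into a polygon, and inflate it starting from the center of $\Delta$. The polygon cannot touch itself, since its edges follow the single-valued vector field $u_n$. This gives almost invariant Jordan domains $V_n$, which play a role similar to that of the pseudo-Siegel disks of \cite{DL22}. The inflation stops only when $V_n$ contains $\overline\Delta$, or when $u_{n+1}/u_n$ has definite size.

In \S\ref{sec:flat} we compare the uniformizations of $V_n$ and $V_{n+1}$, and prove Theorem \ref{thm:critical}. The estimates have the form found by Yoccoz for circle maps \cite{Yoc02} and used for polynomials in \cite{Che25}, \cite{SY25} and \cite{DLZ26}. The finite type hypothesis enters only here, through a version of Fatou's argument that every petal needs a singular value.

In \S\ref{sec:sum} we prove that $\sum_n\sup_{V_n}|u_n|<\infty$. A linking argument shows that two pieces of an orbit cannot stay together through many levels, and the Schwarz lemma turns this into decay. It follows that the Riemann map of $\Delta$ extends continuously to the closed disk.

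\medskip
\noindent\textbf{Notations.}
We write $f^j$ for the $j$-th iterate, $z_j=f^j(z)$ for any point $z$, $\D(z,r)$ for a Euclidean disk, and $\D=\D(0,1)$. Let $p_n/q_n$ be the convergents of $\theta\in(0,1)$, and put
\[
\ell_n=|q_n\theta-p_n|,\qquad \alpha_0=\theta,\qquad \alpha_{n+1}=\ell_{n+1}/\ell_n,\qquad T_n=q_{n+1}.
\]
Then $1/2<\ell_nT_n<1$ and $\alpha_n\alpha_{n+1}<1/2$. If $\|\cdot\|$ denotes the distance to $\mathbb Z$, then $\|j\theta\|\geqslant\ell_n$ for $0<|j|<T_n$. The points $j\theta\in\mathbb R/\mathbb Z$ with $0\leqslant j<T_n$ succeed each other on the circle by the rule $j\mapsto j+q_n \bmod T_n$, with gaps $\ell_n$ or $\ell_n+\ell_{n+1}$.

The letters $c$ and $C$ denote positive constants which may change from line to line. They may depend on $f$, but never on the level $n$. The same applies to $O(\cdot)$ and $\asymp$.

\section{Pulling backs with bounded degree}\label{sec:pull}

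In this section we first show that a domain of bounded mass can be pulled back with bounded degree. Next we show that domains of bounded mass and of a convenient shape exist.

From now on, $f$ and $\Delta$ are as in Theorem \ref{thm:critical}, and $\Delta$ is centered at $0$. Fix an open set $U$ with $\overline\Delta\subset U\Subset W$ such that $f$ has no poles in $\overline U$ and all its critical points in $\overline U$ lie on $\partial\Delta$. By compactness, there exists $\delta>0$ with the following property. If $\dist(z,\Delta)\leqslant\delta$ and $B\ni f(z)$ is a simply connected domain with $\diam B\leqslant\delta$, then the component of $f^{-1}(B)$ containing $z$ is simply connected, lies in $U$, and is mapped properly onto $B$.

\subsection{Domains of bounded mass}

Let $\nu$ be the sum of the area measure on $U$ and the unit masses at the critical points in $U$. Put $U_0=U$ and $U_j=\{z: z_0,\dots,z_{j-1}\in U\}$, and define
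\[
\mu_J=\sum_{j=0}^{J}(f^j)_*(\nu|_{U_j}).
\]
The total mass of $\mu_J$ is at most $CJ$.

Let $E$ be a bounded simply connected domain containing a point $z_j$. For $0<\lambda\leqslant1$, let $E(\lambda)$ be the image of $\D(0,\lambda)$ under a Riemann map $(\D,0)\to(E,z_j)$. The \textit{pullbacks} of $E(\lambda)$ along $z_0,\dots,z_j$ are defined as follows: $B_j(\lambda)=E(\lambda)$, and $B_i(\lambda)$ is the component of $f^{-1}(B_{i+1}(\lambda))$ containing $z_i$.

If $g$ is a Blaschke product of degree at most $d$ and $|g(w)|<1-t$, then one of its factors has modulus less than $1-t/d$ at $w$. Hence every component $B$ of $\{|g|<1-t\}$ has hyperbolic diameter
\begin{equation}\label{equ:Blaschke}
\diam_{\D}B\leqslant C(d)\log(e/t).
\end{equation}

\begin{lem}\label{lem:pull}
Given $M>0$, $\lambda<1$ and $\varepsilon>0$, there exist $d=d(M)$ and $\varepsilon_0>0$ such that the following holds for all large $T$. Suppose that $j\leqslant9T$, that $\dist(z_i,\Delta)\leqslant\varepsilon_0$ for $0\leqslant i\leqslant j$, and that $\mu_{10T}(E)\leqslant M$. Then every $B_i(\lambda)$ is simply connected, has diameter less than $\varepsilon$, and is mapped properly onto $E(\lambda)$ with degree at most $d$.
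\end{lem}

\begin{proof}
For fixed $r>0$, every disk $\D(w,r)$ with $\dist(w,\Delta)\leqslant r/2$ contains one of finitely many closed disks in $\Delta$. The iterated preimages of these under $f|_\Delta$ have area bounded below. Hence
\begin{equation}\label{equ:heavy}
\mu_T(\D(w,r))\geqslant c(r)\,T.
\end{equation}

Put $\lambda_{j+1}=1$. For $i=j,\dots,0$, let $\lambda_i$ be the largest number in $(0,\lambda_{i+1}]$ with $\diam B_i(\lambda_i)\leqslant\delta$. Write $B_i^*=B_i(\lambda_{i+1})$ and $t_i=1-\lambda_i/\lambda_{i+1}$. By the choice of $\delta$, each $B_i^*$ with $i<j$ is a simply connected subdomain of $U_{j-i}$ which is mapped properly onto $E(\lambda_{i+1})$. Therefore
\begin{equation}\label{equ:mass}
\sum_{i<j}\nu(B_i^*)\leqslant M\qquad\text{and}\qquad\mu_T(B_i^*)\leqslant M\quad(0\leqslant i\leqslant j).
\end{equation}
The first inequality bounds the number of critical points met by the pullbacks, so all degrees are at most $d(M)$.

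Suppose $t_i>0$. The domain $B_i((1-t_i/2)\lambda_{i+1})$ has Euclidean diameter greater than $\delta$. By \eqref{equ:Blaschke}, its hyperbolic diameter in $B_i^*$ is at most $C\log(e/t_i)$. This has two consequences. First, $B_i^*\supset\D(z_i,c\,t_i^C)$ by Koebe's theorem. By \eqref{equ:heavy} and \eqref{equ:mass}, for any given $\tau>0$ we have $t_i\leqslant\tau$ if $T$ is large and $\varepsilon_0$ is small. Second, by the Cauchy--Schwarz inequality, a Riemann map $g:(\D,0)\to(B_i^*,z_i)$ satisfies
\[
|g(w)-g(0)|^2\leqslant\frac{\area B_i^*}{\pi}\log\frac1{1-|w|^2}.
\]
Hence $t_i\leqslant e\exp(-c/\area B_i^*)\leqslant C(\area B_i^*)^2$. Together these give
\[
\sum_{i\leqslant j}t_i\leqslant\tau+\sqrt{C\tau}\sum_{i<j}\area B_i^*\leqslant\tau+\sqrt{C\tau}\,M.
\]
For small $\tau$ we obtain $\lambda_0\geqslant(1+\lambda)/2$. Finally, if $\diam B_i(\lambda)\geqslant\varepsilon$, then $B_i^*$ contains a disk of definite radius centered at $z_i$, which again contradicts \eqref{equ:heavy} and \eqref{equ:mass}.
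\end{proof}

We will use the lemma together with the following consequence of \eqref{equ:Blaschke} and Koebe's theorem. For fixed $\lambda<\lambda'<1$, the domain $B_i(\lambda)$ has bounded hyperbolic diameter in $B_i(\lambda')$, and
\begin{equation}\label{equ:collar}
B_i(\lambda')\supset\big\{w:\dist(w,B_i(\lambda))\leqslant c\diam B_i(\lambda)\big\}.
\end{equation}

\subsection{Hooks}

A \textit{hook} is the union of a radius of a circle and a half of this circle starting at the end of the radius. A circle and a radius determine two hooks, whose union contains the circle.

\begin{lem}\label{lem:hook}
Given $K\geqslant4$ and $M_0$, there exists $M$ with the following property. Suppose that $T$ pairwise disjoint disks and a measure $\mu$ of total mass at most $M_0T$ are given. Then for one of these disks $\D(b,r)$, there are a circle centered at $b$, of radius $Kr$ or $2Kr$, and a radius of it, such that the $r/100$-neighborhoods of both hooks have mass at most $M$.
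\end{lem}

\begin{proof}
Let $M_1$ be large. A disk of radius $r/50$ centered in $\D(b,3Kr)$ is called \textit{heavy} for $\D(b,r)$ if its mass exceeds $M_1$. Call $\D(b,r)$ \textit{bad} if it has two heavy disks whose centers are at least $r/5$ apart.

We claim that there are at most $C(K)M_0T/M_1$ bad disks. By disjointness, we can select a definite proportion of them so that, whenever the enlarged disks $\D(b,4Kr)$ of two selected disks meet, their radii differ by a factor of at least $1000K$. We run through the selected disks in order of decreasing radius. We maintain a family of heavy disks in which the distance between any two members is at least the smaller of their radii. The current enlarged disk has diameter less than the radius of any member it meets, so it meets at most one member. Remove this member, if any, and add the two heavy disks of $\D(b,r)$. The family keeps its property and grows at each step. Since it has at most $M_0T/M_1$ members, the claim follows.

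Hence for large $M_1$, some $\D(b,r)$ is not bad and has mass at most $M_1$. The centers of its heavy disks, if any, lie in a disk $\D(p,r/5)$ with $|p-b|\geqslant 49r/50$. Choose the one of the two circles which is farther from $p$, and the radius pointing away from $p$. No point of the two hooks is the center of a heavy disk, so their $r/100$-neighborhoods have mass at most $CKM_1$.
\end{proof}

For fixed $K$, these neighborhoods $E$ are simply connected and have only finitely many shapes. We always take $b$ as the base point. Then $E(\lambda)$ contains the hook for some $\lambda=\lambda(K)<1$.

\section{Almost invariant polygons}\label{sec:polygon}

In this section we first attach a polygon to each orbit along which $f^{q_n}$ and $f^{q_{n+1}}$ are close to translations. Next we show when this property improves itself. Finally we inflate the polygons as far as possible. The level $n$ is large, and we write
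\[
q=q_n,\quad T=T_n,\quad \ell=\ell_n,\quad\alpha=\alpha_{n+1},\quad u=u_n,\quad\tilde u=u_{n+1},\quad v=v_n=u_{n+1}/u_n.
\]
We regard $|u(z)|$ as the \textit{unit} of length at $z$, and put $Q(z,\rho)=Q_n(z,\rho)=\D(z,\rho|u_n(z)|)$.

\subsection{Regular points and their polygons}

We use a small absolute constant $\varepsilon_*$ and an absolute constant $R$ which is large in terms of $\varepsilon_*$. We write $A\approx B$ if $A/B$ can be made as close to $1$ as we wish by these choices. The constants in $O(1/R)$ and $O(1/R+\ell)$ are absolute.

\begin{defi}
A point $z$ with $u(z)\neq0$ is \textit{$\rho$-regular} if the iterates $f^j$, $0\leqslant j\leqslant2T$, map $Q(z,\rho)$ univalently into $U$, and
\begin{equation}\label{equ:regular}
\max\big\{|u'(z)|,\ |\tilde u'(z)|,\ |v(z)+\alpha|\big\}\leqslant\varepsilon_*.
\end{equation}
A point is \textit{flat} if it belongs to $f^i(Q(z,20))$ for some $R/2$-regular $z$ and some $0\leqslant i\leqslant T$.
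\end{defi}

Let $z$ be $R/2$-regular. By Koebe's theorem, $f^T(Q(z,\rho))\subset Q(z,2\rho)$ for $10\leqslant\rho\leqslant R/100$. Hence $f^j$ is univalent on $Q(z,cR)$ for $j\leqslant20T$, with $c$ absolute. Note that
\[
u(w_j)=f^j(w_q)-f^j(w)\qquad\text{and}\qquad(f^q)'(w_j)=(f^q)'(w)\,\frac{(f^j)'(w_q)}{(f^j)'(w)},
\]
and likewise with $T$ in place of $q$. So for $w\in Q(z,2000)$ and $j\leqslant18T$, Koebe's theorem gives
\begin{equation}\label{equ:transport}
\begin{aligned}
u(w_j)&=(f^j)'(w)\,u(w)\,(1+O(1/R)),\quad & u'(w_j)&=u'(z)+O(1/R),\\
v(w_j)&=v(w)\,(1+O(1/R)), & \tilde u'(w_j)&=\tilde u'(z)+O(1/R).
\end{aligned}
\end{equation}
Thus if $x$ is flat and $0\leqslant i\leqslant j\leqslant15T$, then on $Q(x_i,1000)$ we have
\begin{equation}\label{equ:flat}
u\approx u(x_i),\qquad 1-v\approx1+\alpha,\qquad(f^{j-i})'\approx u(x_j)/u(x_i).
\end{equation}
In other words, on this disk $f^q$ and $f^T$ are almost the translations by $u(x_i)$ and $-\alpha u(x_i)$, and all these iterates are almost affine.

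For flat $x$, let $P(x)$ be the closed polygon with vertices $x_0,\dots,x_{T-1}$ and an edge from $x_j$ to $x_{j+q\bmod T}$ for each $j$. The edge vector is $u(x_j)$ if $j+q<T$. Otherwise it is $u(x_j)-\tilde u(x_{j+q-T})\approx(1+\alpha)u(x_j)$. So at each of its points, $P(x)$ almost has the direction of $u$.

\begin{lem}\label{lem:polygon}
The points $x$ for which $P(x)$ is a Jordan curve form an open and closed subset of the set of flat points. For such $x$,
\begin{enumerate}
\item the disks $Q(x_j,1/3)$, $0\leqslant j<T$, are pairwise disjoint;
\item for $j\leqslant10T$, the map $f^j$ is injective on $P(x)$, and every point of $f^j(P(x))$ lies within $1/10$ unit of $P(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $P(x)$ is a Jordan curve. Let $I$ be the segment of length $600|u(x_j)|$ which is centered at $x_j$ and orthogonal to $u(x_j)$. In $Q(x_j,1000)$, every part of the polygon almost has the direction of $u(x_j)$. Hence all crossings of $I$ are in the same direction. But consecutive crossings of a segment by a Jordan curve have opposite directions. So $x_j$ is the only crossing. Following the polygon forwards or backwards from any point of $Q(x_j,200)$, we reach $I$. Therefore $P(x)$ meets $Q(x_j,200)$ only along the almost straight subarc through $x_j$. This gives (1). It also separates non-adjacent edges by a definite number of units, so the Jordan property is closed. It is clearly open.

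By \eqref{equ:flat}, $f^j$ maps the edge starting at $x_i$ to an almost straight arc in the direction of $u$ starting at $x_{i+j}$. The point $x_{i+j}$ is obtained from the vertex $x_{i+j\bmod T}$ by applying $f^T$ at most $10$ times. This gives the second assertion of (2). Suppose that points on the edges starting at $x_i$ and $x_{i'}$ have the same image. Then $x_{i+j\bmod T}$ and $x_{i'+j\bmod T}$ are at most $30$ units apart, and hence at most $31$ edges apart. So $x_i$ and $x_{i'}$ are also at most $31$ edges apart. The two points then lie in $Q(x_i,100)$, where $f^j$ is injective.
\end{proof}

\subsection{Improving the regularity}

Suppose that $z$ is $R/2$-regular and that $p$ lies on the edge of $P(z)$ starting at $z_i$. By \eqref{equ:flat},
\begin{equation}\label{equ:return}
f^{T-i}(p)\in Q(z,4).
\end{equation}

\begin{lem}\label{lem:improve}
There exists $\eta_*>0$ such that the following holds for all large $n$. Let $z$ be $R$-regular, and suppose that $P(z)$ is a Jordan curve meeting $\overline\Delta$. Then $\max_{j<T}|u(z_j)|\to0$ as $n\to\infty$, uniformly in $z$. Moreover, $z$ is $2R$-regular if
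\begin{enumerate}
\item $\partial\Delta$ contains no critical point; or
\item $|v|\leqslant\eta_*$ on $Q(x,30)$ for some vertex $x$ of $P(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
We divide the proof into three steps.

\medskip
\textit{Step 1. Pulling back two hooks}.
By \eqref{equ:return}, there exists $b\in\overline\Delta\cap Q(z,4)$. Then $b_{4T}\in Q(z,20)$, so by Lemma \ref{lem:polygon} the disks $Q(b_j,1/3)$ with $4T\leqslant j<5T$ are disjoint. Apply Lemma \ref{lem:hook} to these disks, with $K=100R$ and $\mu=\mu_{10T}$. We obtain an index $j$, a circle $\Sigma$ centered at $b_j$, and two hooks. By Lemma \ref{lem:pull}, the pullbacks of $E(\lambda)$ along $b_0,\dots,b_j$ have diameter $o(1)$ as $n\to\infty$, for both hooks and every fixed $\lambda<1$. By \eqref{equ:flat}, $B_i(\lambda)$ contains $Q(b_i,c)$. This proves the first assertion.

\medskip
\textit{Step 2. The circle lifts to a closed curve}.
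Put $i=j-3T$ and $G=f^{3T}$. Lift both hooks by $G$, starting at $b_i$. We claim that the lifts contain no critical point of $G$ and have the same endpoint. In case (1) this is clear, since $f$ is injective on all sufficiently small sets near $\overline\Delta$.

In case (2), use the affine coordinate in which $b_i=0$ and $u(b_i)=1$. By \eqref{equ:transport}, we have $|G-\mathrm{id}|\leqslant C\eta_*$ on $\D$. Fix $\lambda\in(\lambda(K),1)$, and let $g:(\D,0)\to(B_i(\lambda),0)$ be a Riemann map, for either hook. Then $|G\circ g|\leqslant CR$. Since $G'(0)\approx1$, the Schwarz lemma gives $|g'(0)|\leqslant CR$, and Step 1 gives $|g'(0)|\geqslant c$. So $g$ belongs to a compact family of univalent maps. The functions $G\circ g-g$ are locally uniformly bounded in $\D$, and they are $O(\eta_*)$ on a fixed neighborhood of $0$. Hence they tend to zero locally uniformly as $\eta_*\to0$. By \eqref{equ:Blaschke}, if $\eta_*$ is small, then $G$ is as close to the identity as we wish on a neighborhood of definite size of each lifted hook. In particular, the two endpoints lie in a common disk on which $G$ is injective. They have the same image, so they coincide.

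\medskip
\textit{Step 3. The conclusion}.
By Step 2, $\Sigma$ lifts homeomorphically to Jordan curves $\Sigma_k$, $i\leqslant k\leqslant j$, which have diameter $o(1)$ and lie near $b_k\in\overline\Delta$. By the argument principle, $f$ maps the interior of $\Sigma_k$ conformally onto that of $\Sigma_{k+1}$. The interior of $\Sigma_k$ contains the lifted radius, and hence $b_k$. Note that $i\leqslant 2T\leqslant j-2T$. By Koebe's theorem, the interior of $\Sigma_{2T}$ contains $Q(b_{2T},7R)\supset Q(z,2R)$. So $z$ is $2R$-regular.
\end{proof}

\subsection{The maximal family of polygons}

We have $u'(0)=e^{\pm2\pi\ii\ell}-1$. So $0$ is a source of the differential equation $\dot w=\mp\ii\,u(w)$. Let $w(t)$ be a non-constant solution with $w(t)\to0$ as $t\to-\infty$, and write $P_t=P(w(t))$.

\begin{prop}\label{prop:family}
For all large $n$, after a translation of the parameter $t$, the polygons $P_t$ with $t\leqslant200$ are disjoint Jordan curves. They bound increasing domains $V(t)\ni0$, and $V(t)\setminus\{0\}=\bigcup_{t'<t}P_{t'}$. Moreover,
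\begin{enumerate}
\item every $x\in V(200)\setminus\{0\}$ is flat, and $P(x)$ is a Jordan curve surrounding $0$;
\item for $j\leqslant10T$ and $t\leqslant150$, the map $f^j:V(t)\to V(t+1)$ is univalent;
\item $P_t$ meets $\overline\Delta$ for every $t\leqslant0$;
\item $\sigma_n:=\sup_{V(150)}|u_n|\to0$, the domain $V(150)$ lies within distance $C\sigma_n$ of $\Delta$, and every compact subset of $\Delta$ lies in $V(0)$ for large $n$;
\item one of the following holds:
\begin{itemize}
\item[(I)] $\overline\Delta\subset\overline{V(0)}$;
\item[(II)] $\partial\Delta$ contains a critical point, $w(0)$ is $R$-regular but not $2R$-regular, and $\sup_{Q(x,30)}|v|>\eta_*$ for every vertex $x$ of $P_0$.
\end{itemize}
\end{enumerate}
\end{prop}

\begin{proof}
The numbers $u'(0)$, $\tilde u'(0)$ and $v(0)+\alpha$ are $O(\ell)$. So for $t$ near $-\infty$, the point $w(t)$ is $R$-regular, and $P_t$ is a Jordan curve in $\Delta$ surrounding $0$. Let $t_*$ be the supremum of the times up to which $w(t)$ is $R$-regular and $P_t$ meets $\overline\Delta$.

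As long as $w(t)$ is $R/2$-regular, $P_t$ is a Jordan curve by Lemma \ref{lem:polygon}. By \eqref{equ:flat}, each of its points moves with velocity $\approx\mp\ii u$, that is, outwards and almost orthogonally at unit speed. So the polygons are disjoint and sweep out $V(t)\setminus\{0\}$. Hence the iterates $f^j$, $j\leqslant10T$, are holomorphic near $\overline{V(t)}$, and the only zero of $u$ there is the simple zero at $0$.

By \eqref{equ:transport}, $u'$ and $\tilde u'$ are constant on $P_t$ up to $O(1/R)$. By the maximum principle they are $O(1/R+\ell)$ on $\overline{V(t)}$. Since $v'=(\tilde u'-vu')/u$, it follows from \eqref{equ:transport} that $v$ is constant on $P_t$ up to $O(1/R+\ell)$. Applying the maximum principle again, we obtain
\begin{equation}\label{equ:better}
\max\big\{|u'|,\ |\tilde u'|,\ |v+\alpha|\big\}=O(1/R+\ell)\quad\text{on }\overline{V(t)}.
\end{equation}

The area of $V(t)\subset U$ grows at a rate of at least $c\,(\operatorname{length}P_t)^2/T$. So $t_*$ is finite, and we normalize $t_*=0$. Since $|\frac{d}{dt}\log u(w(t))|\leqslant\varepsilon_*$, we can pass to the limit: $w(0)$ is $R$-regular, and (3) holds. For $0\leqslant t\leqslant200$ the solution stays in $Q(w(0),300)$, so it is $R/2$-regular by \eqref{equ:transport} and \eqref{equ:better}. Now (1) follows from Lemma \ref{lem:polygon} and connectedness. By the velocity estimate, if $x\in P_t$, $\rho\leqslant50$ and $t+2\rho\leqslant200$, then
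\begin{equation}\label{equ:between}
Q(x,\rho)\text{ lies between }P_{t-2\rho}\text{ and }P_{t+2\rho}.
\end{equation}
So (2) follows from Lemma \ref{lem:polygon}(2) and the argument principle.

If $w(0)$ is not $2R$-regular, then (II) holds by Lemma \ref{lem:improve}. Otherwise, by \eqref{equ:better}, $w(t)$ is $R$-regular for small $t>0$. Then $P_t$ misses the connected set $\overline\Delta$ for arbitrarily small $t>0$, and (I) holds.

By Lemma \ref{lem:improve}, \eqref{equ:flat} and the maximum principle, $\sigma_n\to0$. By (3) and \eqref{equ:return}, every vertex of $P_t$ with $t\leqslant0$ lies within $5$ units of $\overline\Delta$. This gives the second assertion of (4). Finally, let $Z\Subset\Delta$ be an invariant closed subdisk. If $P_0$ meets $Z$ and $n$ is large, then $Q(w(0),2R)\subset\Delta$ by \eqref{equ:return}. So $w(0)$ is $2R$-regular, (I) holds, and $P_0\cap\Delta=\emptyset$, which is absurd. Hence $Z\subset V(0)$.
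\end{proof}

For each level $n$, we put
\[
V_n=V(100)\qquad\text{and}\qquad V_n'=V(50).
\]
Since $0<q_k<T_n$ for $k\leqslant n$, Lemma \ref{lem:polygon}(1) gives
\begin{equation}\label{equ:monotone}
|u_n|\leqslant3|u_k|\quad\text{on }V_n,\quad\text{for all }k\leqslant n.
\end{equation}

\section{Flat coordinates and the proof of Theorem \ref{thm:critical}}\label{sec:flat}

In this section we first identify $V_n\setminus\{0\}$ with a flat half-cylinder. Next we show that $v_n$ cannot vanish to high order, and use this to compare different levels. Finally we prove Theorem \ref{thm:critical}. All levels are assumed to be large.

\subsection{Flat coordinates}

Let $\psi_n:(\D,0)\to(V_n,0)$ be the Riemann map with $\psi_n'(0)>0$. Put $\chi_n(\zeta)=\psi_n(e^{2\pi\ii\ell_n\zeta})$ for $\im\zeta>0$. Its inverse $\phi_n$ is defined modulo $\ell_n^{-1}\mathbb Z$. We call $y_n=\im\phi_n$ the \textit{height}, with $y_n(0)=+\infty$, and write $d_n$ for the distance given by $|d\phi_n|$. Thus $2\pi\ell_ny_n$ is the Green function of $V_n$ with pole at $0$. Sets such as $\{y_n\geqslant Y\}$ are understood as subsets of $V_n$.

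\begin{lem}\label{lem:flat}
There exists $\kappa>0$, independent of $n$, such that
\begin{enumerate}
\item $y_n\geqslant3\kappa$ on $V(90)$, and $y_n\leqslant C$ on $V_n\setminus V(0)$;
\item $|u_n\phi_n'|\asymp1$ on $\{y_n\geqslant\kappa\}$;
\item $|y_n(z_j)-y_n(z)|\leqslant C$ for $z\in V(90)\setminus\{0\}$ and $j\leqslant10T_n$;
\item if $y_n(z)\geqslant C$, then $\operatorname{Re}\phi_n$ is monotone along $P(z)$ and changes by an amount between $1/2$ and $3$ along each edge, so that $d_n(z_i,z_j)\asymp\|(i-j)\theta\|/\ell_n$ for $0\leqslant i<j<T_n$;
\item $y_n\geqslant c|t|$ on $P_t$ for $t\leqslant0$;
\item $\psi_n$ converges locally uniformly to the Riemann map $\psi$ of $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $t\in\{99,100,101\}$, let $y^t$ be the Green function of $V(t)$ divided by $2\pi\ell$. Fix $t'\in[0,95]$. The distance from $P_{t'}$ to $\partial V(t)$ is everywhere comparable to one unit. So in the hyperbolic metric of $V(t)$, the edges of $P_{t'}$ have bounded length and its vertices are uniformly separated. Since $P_{t'}$ surrounds $0$ and has length $O(T)$, the maximum of $y^t$ over the vertices is at least $c$. Since $\{y^t\geqslant Y\}$ contains only $O(1+T/Y)$ separated points, the minimum is at most $C$. By the Schwarz lemma, $y^{t+1}\circ f^j\geqslant y^t$. Moreover, any vertex is mapped by some $f^j$, $j<T$, to within bounded hyperbolic distance of any other. Hence, over the vertices,
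\[
\min y^{100}\geqslant c\max y^{99}\geqslant c\qquad\text{and}\qquad\max y^{100}\leqslant C\min y^{101}\leqslant C.
\]
So $y_n\asymp1$ on $P_{t'}$, and (1) follows from the maximum principle.

(2) On $P_0$ this follows from Koebe's theorem. A point of $\{y_n\geqslant\kappa\}\setminus V(0)$ is at bounded hyperbolic distance from $P_0$. In $V_n\setminus V(0)$ we have $|u'|\leqslant1$ and $\dist(\cdot,\partial V_n)\leqslant C|u|$, so $\log|u|$ is Lipschitz for the hyperbolic metric there. This gives (2) outside $V(0)$. Inside $V(0)$, the function $u\phi_n'$ is holomorphic and has no zeros, so the same bounds hold.

(3) The function $y_n\circ f^j-y_n$ is harmonic in $V(90)$, and it is $O(1)$ on $P_{90}$.

(4) Let $y=y_n(z)$ be large. By (3), the map $F=\phi_n\circ f^j\circ\chi_n$ satisfies $\im(F-\mathrm{id})=O(1)$, and hence $F'=1+O(1/y)$ at $\phi_n(z)$. By \eqref{equ:transport}, the function $g=u\phi_n'$ satisfies $g(z_j)=g(z)(1+O(1/R))+O(1/y)$. By (2) and Cauchy's estimate, it varies by $O(1/y)$ along each edge. So by the maximum principle, $g$ is within $1/10$ of $g(0)=\pm1+O(\ell)$ on $P(z)$. This gives (4).

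(5) The region between $P_t$ and $P_0$ has area $\asymp T|t|$ in the metric $|dz|/|u|$. Its flat area is at most $\ell^{-1}\max_{P_t}y_n$, and $y_n$ varies by $O(1)$ on $P_t$. Now use (1) and (2).

(6) By Proposition \ref{prop:family}(4), the image of any limit of $\psi_n$ lies between $\Delta$ and $\overline\Delta$. By (3) with $j=1$, this limit conjugates $f$ to a rotation. So its image is $\Delta$, by maximality.
\end{proof}

We will use Beurling's projection theorem \cite{Ahl73} in the following form. If a curve in a disk tends to the boundary and passes within hyperbolic distance $r$ of a point, then its harmonic measure seen from this point is at least $ce^{-r}$.

\begin{lem}\label{lem:nested}
There exists $C_0$ such that $\{y_{n+1}\geqslant C_0\}\subset V_n'$, and on this set
\begin{equation}\label{equ:v-bound}
|v_n|\leqslant C\big(\alpha_{n+1}+1/y_{n+1}\big).
\end{equation}
\end{lem}

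\begin{proof}
Let $y=y_{n+1}(z)$ be large. By Lemma \ref{lem:flat}(4), $d_{n+1}(z,z_{q_n})\asymp1/\alpha$. Koebe's theorem for $\chi_{n+1}$ gives $|u_n(z)|\geqslant c\min\{y,1/\alpha\}|u_{n+1}(z)|$, which is \eqref{equ:v-bound}. It also gives $|u_n(z)|\leqslant C|u_{n+1}(z)|/\alpha$ if $y\geqslant C/\alpha$. Since the circumference $1/\ell_{n+1}$ is much larger than $1/\alpha$, there exists $C_1$ such that
\begin{equation}\label{equ:room}
Q_n(z,3R)\subset V_{n+1}\quad\text{if }y_{n+1}(z)\geqslant C_1/\alpha.
\end{equation}

Suppose that (I) holds at level $n$. A point $z\neq0$ of $\{y_{n+1}\geqslant C_0\}$ lies on a polygon of level $n+1$ which meets $\overline\Delta$. So $|z-b|\leqslant10|u_{n+1}(b)|<11|u_n(b)|$ for some $b\in\overline\Delta$. By (I) and \eqref{equ:between}, $z\in V_n'$.

Suppose that (II) holds. Since $\{y_{n+1}\geqslant C_0\}$ is connected and contains $0$, it suffices to show that it misses the polygon $P_0$ of level $n$. Assume that $z$ is a common point. If $\alpha\geqslant2C_1/C_0$, then by \eqref{equ:return}, Lemma \ref{lem:flat}(3) and \eqref{equ:room} we have $Q_n(w(0),2R)\subset V_{n+1}$. So $w(0)$ is $2R$-regular, contrary to (II). If $\alpha<2C_1/C_0$, then by \eqref{equ:v-bound} we have $|v_n|\leqslant C/C_0$ along a curve from $z$ to $0$. This curve leaves $Q_n(z,500)$, and $|v_n|\leqslant2$ on this disk. By Beurling's theorem, $|v_n|\leqslant\eta_*$ on $Q_n(z,40)$ if $C_0$ is large. This also contradicts (II).
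\end{proof}

\subsection{The doubling property}

Put $M_n(y)=\log\max_{\{y_n=y\}}|v_n|$ for $y>0$. By Hadamard's theorem, this function is convex and non-increasing, and $M_n\leqslant\log2$. We say that $f$ has the \textit{doubling property} if
\begin{equation}\label{equ:doubling}
M_n(2\kappa)-M_n(3\kappa)\leqslant C\quad\text{for all large }n.
\end{equation}

\begin{lem}\label{lem:doubling}
The doubling property holds if
\begin{enumerate}
\item $\partial\Delta$ contains a critical point, in which case $M_n(3\kappa)\geqslant\log\eta_*$; or
\item near $\partial\Delta$, the map $f$ is conformally conjugate to a restriction of a map of finite type.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), alternative (I) is impossible since $f$ is univalent on $V_n$. So the assertion follows from (II), \eqref{equ:between} and Lemma \ref{lem:flat}(1). In case (2), assume that the difference in \eqref{equ:doubling} tends to infinity along a sequence of levels.

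\medskip
\textit{Step 1. Rescaling to an exponential vector field}.
This is the argument of Wiman and Valiron. Let $\omega=-M_n'$ be the right derivative. It is non-increasing, and $\beta:=\omega(2\kappa)^{-1/4}\to0$. Put $h_0=2\kappa$ and $h_{k+1}=h_k-\omega(h_k)^{-1/2}$. As long as $\omega(h_{k+1})>(1+\beta)\omega(h_k)$, the steps have sum $O(\beta)<\kappa$. Since $\omega(\kappa)$ is finite, there is a first $k$ with $\omega(h_{k+1})\leqslant(1+\beta)\omega(h_k)$. Put $\omega_*=\omega(h_k)$, and let $\zeta_*$ be a maximum point of $|v\circ\chi_n|$ at height $(h_k+h_{k+1})/2$. The functions
\[
\zeta\mapsto v(\chi_n(\zeta_*+\zeta/\omega_*))\big/v(\chi_n(\zeta_*))
\]
are equal to $1$ at $0$, and are bounded by $e^{-\im\zeta+o(1)}$ on compact sets. By Liouville's theorem they converge to $e^{\ii\zeta}$. By convexity, $\omega_*|v(\chi_n(\zeta_*))|\leqslant2\omega_*e^{-\kappa\omega_*}\to0$.

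The point $\chi_n(\zeta_*)$ and its first $T$ iterates approach $\partial\Delta$. So we may work on the sphere of the finite type map, which we also call $f$. By Lemma \ref{lem:flat}(2), in a suitable affine coordinate $x$ at the scale $|u|/\omega_*$, the map $F=f^T$ has the form
\[
F(x)=x-\tau\,(e^x+o(1))\quad\text{uniformly on compact sets},\qquad0<\tau\to0.
\]
By Lemma \ref{lem:polygon}(1), for $x$ in a compact set, the points $f^j(x)$ with $0<j<T$ tend uniformly to $\infty$ in this coordinate.

\medskip
\textit{Step 2. A petal without singular values}.
In the variable $\xi=e^{-x}$, the map $F$ is $\xi\mapsto\xi+\tau(1+o(1))$. Let $S$ be the finite singular set and $J=\lfloor1/\tau\rfloor$. Consider the domains
\[
O_k=\{-\log\xi+2\pi\ii k:\ |\xi-1|<1/2\},\qquad0\leqslant k\leqslant\sharp S.
\]
Under $J$ iterates of $F$, a point of $O_k$ stays in a bounded part of the strip $|\im x-2\pi k|<\pi/2$. So it visits no other $O_{k'}$ during $JT$ iterates of $f$. Hence for each $s\in S$, the first $JT$ points of the orbit of $s$ meet at most one of these domains. Thus some $O_k$ contains no singular value of $F^J$, and we may assume that $k$ is fixed.

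Near $\xi=\ii/4$, the maps $F^J$ converge to $\xi\mapsto\xi+1$. Their local inverses extend to univalent maps $O_k\to\EC$. These converge near $\xi=1+\ii/4$ to the non-constant function $-\log(\xi-1)+2\pi\ii k$, and hence form a normal family. So $\log(\xi-1)$ extends meromorphically to $|\xi-1|<1/2$, which is absurd.
\end{proof}

\subsection{Comparing the levels}

In this subsection we assume the doubling property. Put $\eta_n=e^{M_n(2\kappa)}$. Then $\alpha_{n+1}\leqslant|v_n(0)|\leqslant\eta_n\leqslant2$.

\begin{lem}\label{lem:lift}
Let $\alpha=\alpha_{n+1}$ and $\eta=\eta_n$. If $z,z'\in\{y_{n+1}\geqslant C_0\}$, $d_{n+1}(z,z')\leqslant s$ and $y=y_{n+1}(z)$, then
\begin{align}
d_n(z,z')&\leqslant\alpha s+C\log(2+\eta s),\label{equ:upper}\\
y_n(z)&\geqslant\alpha y+c\log\big(2+\eta\min\{y,1/\alpha\}\big)-C.\label{equ:lower}
\end{align}
\end{lem}

\begin{proof}
Let $L$ be a branch of $\phi_n\circ\chi_{n+1}$ on $\{\im\zeta\geqslant C_0\}$. By Lemma \ref{lem:flat}(2), $|L'|\asymp|v_n\circ\chi_{n+1}|$. So by \eqref{equ:v-bound},
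\begin{equation}\label{equ:L-prime}
|L'(\zeta)|\leqslant C\min\{\eta,\ \alpha+1/\im\zeta\}.
\end{equation}
The function $H=\im L-\alpha\im\zeta$ is harmonic, periodic and bounded. Put $Y=2C_0/\alpha$, and take the first $T_n$ points of an orbit starting on the line $\im\zeta=Y$. By Lemma \ref{lem:flat}(3) and (4), they stay within $O(1)$ of this line, they are $O(1/\alpha)$-dense along it, and $H$ varies by $O(1)$ on them. Since $|\nabla H|=O(\alpha)$ near the line, $H$ is constant up to $O(1)$ on the line, and hence also above it. So $|L'-\alpha|\leqslant C/\im\zeta$ for $\im\zeta\geqslant2Y$. Together with \eqref{equ:L-prime}, this gives
\[
|L'(\zeta)-\alpha|\leqslant C\min\{\eta,\ 1/\im\zeta\}\quad\text{for }\im\zeta\geqslant C_0.
\]
Integrating along a path which goes up by $s$, then across, and then down, we obtain \eqref{equ:upper}.

Since $H$ is constant up to $O(1)$ above the line, it suffices to prove \eqref{equ:lower} for $y\leqslant Y$. By \eqref{equ:v-bound}, $|v_n|\leqslant C/y$ along a curve $\gamma\subset V_n'$ from $z$ to $0$. By \eqref{equ:transport}, the same holds on $f^j(\gamma)\subset\{y_n\geqslant3\kappa\}$ for $j<T_n$. By \eqref{equ:doubling}, there is a point $p$ with $y_n(p)=3\kappa$ and $|v_n(p)|\geqslant c\eta$. The polygon $P(z)$ of level $n$ surrounds $0$ and has edges of bounded flat length. So we can choose $j$ with $\operatorname{Re}(\phi_n(z_j)-\phi_n(p))=O(1)$. In the half-plane $\{\im\zeta>2\kappa\}$, where $|v_n\circ\chi_n|\leqslant\eta$, the hyperbolic distance from $\phi_n(p)$ to $\phi_n(z_j)$ is at most $\log(1+y_n(z))+C$. By Beurling's theorem and the two-constants theorem,
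\[
\log(\eta y/C)\leqslant C\,(1+y_n(z)).
\]
Since $\alpha y\leqslant2C_0$, this gives \eqref{equ:lower}.
\end{proof}

The constants in \eqref{equ:upper} and \eqref{equ:lower} differ. The next lemma shows that this loss does not accumulate over the levels. Fix $C_*$ larger than the constant in \eqref{equ:upper}, and so large that
\begin{equation}\label{equ:C-star}
C_*\log(2+\eta_*s)\geqslant\log s\quad\text{for all }s>0.
\end{equation}
Fix a small $\rho_0>0$, and then a large $A$. For a given level $N$ and $s\geqslant0$, define
\[
X_N(s)=s,\qquad X_k(s)=\alpha_{k+1}X_{k+1}(s)+C_*\log\big(2+\eta_kX_{k+1}(s)\big)\quad(k<N).
\]
Put $s_{N+1}=0$, and let $s_k$ be the least $s$ such that $X_i(s)\geqslant A$ for all $k\leqslant i\leqslant N$. Then $s_k\geqslant s_{k+1}$, and $X_k(s_k)=A$ whenever $s_k>s_{k+1}$.

\begin{lem}\label{lem:levels}
For all large $k\leqslant N$, the following hold.
\begin{enumerate}
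\item If $s\geqslant s_k$, then $\{y_N\geqslant\rho_0s\}\subset\{y_k\geqslant\rho_0X_k(s)/2\}\subset V_k'$.
\item Two points of $V_N'\cap\{y_N\geqslant\rho_0s_{k+1}\}$ at $d_N$-distance at most $s$ lie in $V_k'$, at $d_k$-distance at most $X_k(s)$.
\item For fixed $k$, we have $\liminf_{N\to\infty}\ell_Ns_k>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\alpha_{i+1}\alpha_{i+2}<1/2$ and $A$ is large, $X_i\leqslant\frac34X_{i+2}$ for $k\leqslant i\leqslant N-2$. Hence
\begin{equation}\label{equ:errors}
\sum_{i=k}^N\frac{\log X_i}{X_i}\leqslant C\,\frac{\log A}{A}.
\end{equation}
Suppose that $y_{i+1}(z)\geqslant\rho X$, where $X=X_{i+1}$ and $\rho_0/2\leqslant\rho\leqslant\rho_0$. With $\alpha=\alpha_{i+1}$ and $\eta=\eta_i$, we have
\[
\log(2+\eta X)\leqslant\log\big(2+\eta\min\{\rho X,1/\alpha\}\big)+\log(2+\alpha X)+\log(1/\rho).
\]
We may assume that $\rho_0C_*$ is less than the constant $c$ in \eqref{equ:lower}. Then \eqref{equ:lower} gives $y_i(z)\geqslant\rho X_i-C\log X_i$, with $C$ independent of $A$. So $\rho$ decreases by at most $C(\log X_i)/X_i$ at each level. By \eqref{equ:errors}, it stays above $\rho_0/2$. The last inclusion follows from Lemma \ref{lem:flat}(1).

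(2) By (1), both points have height at least $C_0$ at the levels $k+1,\dots,N$. Apply Lemma \ref{lem:nested} and \eqref{equ:upper}.

(3) By Proposition \ref{prop:family}(3) and Lemma \ref{lem:flat}(1), there is a point $b\in\Delta$ outside $\{y_k\geqslant\rho_0A/2\}$. By (1), $\rho_0s_k>y_N(b)$. By Lemma \ref{lem:flat}(6), $\ell_Ny_N(b)$ has a positive limit.
\end{proof}

A curve $\Gamma:[0,\infty)\to V_N'$ is called a \textit{ray} if it is $1$-Lipschitz for $d_N$ and $y_N(\Gamma(s))\geqslant\rho_0s$. By Lemma \ref{lem:levels}(2), for every ray and all large $k\leqslant N$,
\begin{equation}\label{equ:pieces}
\Gamma([s_{k+1},s_k])\text{ lies in }V_k'\text{ and has }d_k\text{-diameter at most }A.
\end{equation}

\subsection{Proof of Theorem \ref{thm:critical}}

We recall two classical results. The Brjuno function is given by $\mathcal B(\alpha_{N+1})=\ell_N^{-1}\sum_{k\geqslant N}\ell_k\log(1/\alpha_{k+1})$, with $\ell_{-1}=1$. For $0<\alpha<1$, put
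\[
h_\alpha(y)=
\begin{cases}
e^y&\text{if }y\leqslant\log(1/\alpha),\\
\alpha^{-1}\big(y-\log(1/\alpha)+1\big)&\text{if }y\geqslant\log(1/\alpha).
\end{cases}
\]

\begin{thm}[{\cite[\S2.5]{Yoc02}}]\label{thm:Yoccoz}
We have $\theta\in\MH$ if and only if $\mathcal B(\theta)<\infty$ and for every $m\geqslant0$ there exists $n\geqslant m$ such that $h_{\alpha_{n-1}}\circ\cdots\circ h_{\alpha_m}(0)\geqslant\mathcal B(\alpha_n)$.
\end{thm}

\begin{thm}[\cite{Her85}, see also \cite{PM97}]\label{thm:Herman}
If $\Delta\Subset W$ and $\theta\in\MH$, then $f$ is not univalent on any Jordan domain containing $\overline\Delta$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Suppose that $\partial\Delta$ contains no critical point. Then (I) holds in Proposition \ref{prop:family}, so $f$ is univalent on the Jordan domain $V_n\supset\overline\Delta$. By Theorem \ref{thm:Herman}, $\theta\notin\MH$.

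Suppose that $\partial\Delta$ contains a critical point. By Lemma \ref{lem:doubling}, the doubling property holds and $\eta_n\geqslant\eta_*$. Letting $z\to0$ in \eqref{equ:lower}, we obtain
\[
\log\psi_n'(0)-\log\psi_{n+1}'(0)\geqslant\ell_n\big(c\log(1/\alpha_{n+1})-C\big).
\]
Since $\psi_n'(0)\to\psi'(0)>0$, summation gives $\mathcal B(\theta)<\infty$. In particular, $\ell_N\mathcal B(\alpha_{N+1})\to0$.

Given $m$, fix a large level $m'\geqslant m+A$. By Lemma \ref{lem:levels}(3), for large $N$ the number $s=\mathcal B(\alpha_{N+1})$ is less than $s_{m'}$. So $X_k(s)<A$ for some $k\in[m',N]$. By \eqref{equ:C-star}, we have $X_{i+1}\leqslant h_{\alpha_{i+1}}(X_i)$. Hence
\[
\mathcal B(\alpha_{N+1})\leqslant h_{\alpha_N}\circ\cdots\circ h_{\alpha_{k+1}}(A).
\]
Since $h_\alpha(y)\geqslant y+1$, we also have $A\leqslant h_{\alpha_k}\circ\cdots\circ h_{\alpha_m}(0)$. By Theorem \ref{thm:Yoccoz}, $\theta\in\MH$.
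\end{proof}

\section{Summability and the proofs of Theorems \ref{thm:rational} and \ref{thm:Jordan}}\label{sec:sum}

By \eqref{equ:pieces}, a ray is made of one piece of bounded size for each level. In this section we first show that these sizes are summable. Then we prove that $\partial\Delta$ is a Jordan curve, and finally we reduce Herman rings to Siegel disks.

\subsection{The summability of the units}

\begin{prop}\label{prop:sum}
If $f$ has the doubling property, then $\sigma_N\leqslant C\exp(-c\sqrt N/\log N)$. In particular, $\sum_N\sigma_N<\infty$.
\end{prop}

\begin{proof}
Let $N$ be large, and let $z=f^{i_0}(w(0))$ be a vertex of the polygon $P_0$ of level $N$ at which $|u_N|$ is maximal. By \eqref{equ:flat} and the maximum principle, $\sigma_N\leqslant2|u_N(z)|$. We consider the levels $k$ with $N/2\leqslant k\leqslant N-10$. For these, $10T_k<T_N$. We divide the proof into several steps.

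\medskip
\textit{Step 1. Disjoint arcs and their covering disks}.
By Lemma \ref{lem:flat}(2) and (5), the curve $\Gamma(s)=f^{i_0}(w(-cs))$ is a ray starting at $z$, if $c$ and then $\rho_0$ are small. Put $\Gamma_j=f^j(\Gamma)$. The points $f^j(w(t))$, $0\leqslant j<T_N$, are the vertices of the disjoint Jordan curves $P_t$, and $f^{i_0}$ is univalent on $V_N$. Hence the arcs $\Gamma_j$ with $0\leqslant j<T_N$ are pairwise disjoint. Each of them runs from $z_j$ towards $0$ and meets every Jordan curve $f^{i_0}(P_t)$, $t\leqslant 0$, exactly once. Their cyclic order on this curve is that of the angles $j\theta$.

By \eqref{equ:pieces} and Lemma \ref{lem:flat}(2), the arc $\Gamma([0,s_k])$ is covered by $O(N)$ disks of the form $Q_i(x,1/10)$, where $k\leqslant i\leqslant N$ and $x\in V_i'$. The rest of $\Gamma$ lies in $V_k'$. By Lemma \ref{lem:levels}(1) and (2), the part of this rest on which $y_k\leqslant3N^2$ has $d_k$-diameter $O(N^2)$. So it is covered by $O(N^4)$ disks of the same form, with $i=k$. To each of all these disks we associate the family of \textit{covering disks}
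\[
Q_i(x_j,1/9)\supset f^j(Q_i(x,1/10)),\qquad0\leqslant j\leqslant5T_k.
\]
By Lemma \ref{lem:polygon}(1), each of these $O(N^4)$ families covers any point at most $6$ times. By Lemma \ref{lem:flat}(3), the covering disks cover $\Gamma_j\setminus\{y_k\geqslant2N^2\}$ for $j\leqslant5T_k$.

\medskip
\textit{Step 2. Deep levels}.
Call $k$ \textit{deep} if $z_j\in\{y_k\geqslant N^2\}$ for some $j\leqslant3T_k$, and \textit{shallow} otherwise. We claim that $z\in V_k$ for every deep $k$. If a covering disk contains a point $p$ with $y_k(p)\geqslant N^2/2$, then it lies in $Q_k(p,1)$ by \eqref{equ:monotone}. So it lies in $V_k$ and has bounded $d_k$-diameter. The connected set $f^j(\Gamma([0,s_k]))$ is covered by $O(N)$ covering disks, so it lies in $\{y_k\geqslant N^2-CN\}$. By Lemma \ref{lem:flat}(3), $y_k(\Gamma(s_k))\geqslant N^2-CN$. The same argument at time $0$ now shows that $\Gamma([0,s_k])\subset V_k$. This proves the claim.

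If $k$ and $k+1$ are deep, then $|u_{k+2}(z)|\leqslant\frac35|u_k(z)|$ by \eqref{equ:better}. By \eqref{equ:monotone}, passing from a deep level to the next deep level, or to the level $N$, increases $|u_k(z)|$ by a factor of at most $3$. So if fewer than $\sqrt N$ levels are shallow, then $|u_N(z)|\leqslant C^{\sqrt N}(3/5)^{N/4}$, and we are done. In the following we assume that at least $\sqrt N$ levels are shallow.

\medskip
\textit{Step 3. A pullback for each shallow level}.
Let $k$ be shallow and $T=T_k$. Let $\mu$ be the sum of the following measures:
\begin{itemize}
\item the measure $\mu_{10T}$;
\item a mass $N^{-4}$ at the center of each covering disk;
\item unit masses at $T$ points equally spaced, with respect to $d_k$, on $\{y_k=2N^2\}$.
\end{itemize}
Its total mass is $O(T)$. For $2T\leqslant j<3T$, let $2r_j$ be the distance from $z_j$ to the nearest other point $z_i$ with $2T\leqslant i<3T$. The disks $\D(z_j,r_j)$ are disjoint. Lemma \ref{lem:hook}, with $K=4$, gives an index $j=j(k)$ and two hooks centered at $z_j$ whose neighborhoods have bounded mass. By Lemma \ref{lem:pull}, the hooks and their pullbacks along $z_0,\dots,z_j$ are small. By Proposition \ref{prop:family}(4), they stay away from $0$.

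Let $z_{j+m}$ be the nearest point to $z_j$, where $m=m(k)$ and $0<|m|<T$. It lies inside the circle of the hooks. So $\Gamma_{j+m}$ meets one of the two hooks. Let $E$ be the neighborhood of this hook. Fix $\lambda(4)<\lambda'<\lambda''<1$, and let $\Omega_k=B_0(\lambda')\ni z$ be the pullback of $E(\lambda')$ to time $0$. By Lemma \ref{lem:pull} and \eqref{equ:Blaschke}, there is a point $p(k)\in\Omega_k$ such that
\begin{equation}\label{equ:witness}
\dist_{\Omega_k}(z,p(k))\leqslant C\qquad\text{and}\qquad f^{j(k)}(p(k))\in\Gamma_{j(k)+m(k)},
\end{equation}
where $\dist_{\Omega_k}$ is the hyperbolic distance.

\medskip
\textit{Step 4. The domain $E(\lambda'')$ meets only $O(N^4)$ of the arcs $\Gamma_i$, $0\leqslant i\leqslant5T$}.
Note that $\diam E\leqslant Cr_j$, and that $E$ contains the $cr_j$-neighborhood of $E(\lambda'')$. Suppose that $E(\lambda'')$ meets $\{y_k\geqslant2N^2\}$. Since $k$ is shallow, $E(\lambda'')$ then contains a point $p$ with $y_k(p)=2N^2$, and by Koebe's theorem
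\[
Cr_j\geqslant|p-z_j|\geqslant cN^2/|\phi_k'(p)|.
\]
So $E$ contains at least $cN^2$ of the unit masses, which is impossible for large $N$.

Hence the arcs $\Gamma_i$ can meet $E(\lambda'')$ only within their covering disks. Consider the covering disks which meet $E(\lambda'')$. Those of radius less than $cr_j$ have their centers in $E$, so there are $O(N^4)$ of them. By comparing areas, each family contains only boundedly many larger ones. This proves the assertion.

\medskip
\textit{Step 5. Linking}.
Let $k$ and $k'\geqslant k+10$ be shallow, and suppose that $p(k)\in\Omega_{k'}$. We claim that
\begin{equation}\label{equ:gap}
k'-k\leqslant C\log N.
\end{equation}
Put $T=T_{k'}$, $j'=j(k')$ and $m=m(k)$. Let $E$ be the domain chosen at level $k'$, and write $B_i=B_i(\lambda')$ and $B_i^+=B_i(\lambda'')$ for its pullbacks. Let $\Lambda$ be the set of integers $l$ with $|l|\leqslant2T$ such that $E(\lambda'')$ meets $\Gamma_{j'+l}$. By Step 4, $\sharp\Lambda=O(N^4)$. By forward iteration,
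\begin{equation}\label{equ:lag}
B_i^+\cap\Gamma_{i+l}\neq\emptyset\ \text{ and }\ |l|\leqslant 2T\quad\Longrightarrow\quad l\in\Lambda.
\end{equation}
By \eqref{equ:witness}, for every $i\in[T,2T]$ the domain $B_i$ meets both $\Gamma_i$ and $\Gamma_{i+m}$.

Consider the integers $l\in(0,T)$ for which $l\theta$ lies strictly inside the shorter arc between $0$ and $m\theta$. Since $\|m\theta\|\geqslant\ell_k$, there are at least $\ell_k/(2\ell_{k'})-2$ of them. For each such $l$, the pairs $\{0,m\theta\}$ and $\{l\theta,(l+m)\theta\}$ are linked on the circle. Two disjoint paths outside a Jordan domain cannot join linked pairs of its boundary points. We apply this to the interior of $f^{i_0}(P_t)$ with $t$ near $-\infty$, and conclude that
\[
\big(\Gamma_T\cup B_T\cup\Gamma_{T+m}\big)\cap\big(\Gamma_{T+l}\cup B_{T+l}\cup\Gamma_{T+l+m}\big)\neq\emptyset.
\]
The four arcs are disjoint. So by \eqref{equ:lag}, either one of $l$, $l+m$, $-l$, $m-l$ belongs to $\Lambda$, or $B_T\cap B_{T+l}\neq\emptyset$.

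Suppose that $B_T\cap B_{T+l}\neq\emptyset$. Let $c$ be the constant in \eqref{equ:collar} for the pair $\lambda'<\lambda''$, and put $e_i=\diam B_i$. If $e_{T+l}\leqslant ce_T$, then $z_{T+l}\in B_T^+$ and $l\in\Lambda$. If $e_T\leqslant ce_{T+l}$, then $-l\in\Lambda$ for the same reason. For the remaining $l$, the points $z_{T+l}$ lie in $\D(z_T,(1+1/c)e_T)$. Cover this disk by boundedly many disks of diameter $c^2e_T$. If $z_{T+l}$ and $z_{T+l'}$ lie in the same one, then $z_{T+l'}\in B_{T+l}^+$ and $l'-l\in\Lambda$.

So the total number of integers $l$ under consideration is $O(\sharp\Lambda)$. Hence $\ell_k/\ell_{k'}=O(N^4)$, which gives \eqref{equ:gap}.

\medskip
\textit{Step 6. The conclusion}.
By \eqref{equ:gap}, we can choose shallow levels $k_1<\dots<k_J$, with $J\geqslant c\sqrt N/\log N$, such that $p(k_a)\notin\Omega_{k_b}$ whenever $a<b$. Put
\[
W_a=\bigcup_{b\geqslant a}\Omega_{k_b}.
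\]
These are subdomains of $U$ containing $z$, and $W_{a+1}\subset W_a\setminus\{p(k_a)\}$. By \eqref{equ:witness}, the omitted point is at bounded hyperbolic distance from $z$ in $W_a$. Lifting to the universal cover of $W_a$ and comparing with a punctured disk, we see that the hyperbolic density of $W_{a+1}$ at $z$ is at least $1+c$ times that of $W_a$. Hence
\[
\dist(z,\partial\Omega_{k_J})\leqslant C(1+c)^{-J}.
\]
On the other hand, for $j=j(k_J)$ we have $r_j\geqslant|u_N(z_j)|/6$ by Lemma \ref{lem:polygon}(1) at level $N$. So $\Omega_{k_J}\supset Q_N(z,c)$ by \eqref{equ:flat}. Therefore $|u_N(z)|\leqslant C(1+c)^{-J}$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Jordan}}

By Theorem \ref{thm:critical} and Lemma \ref{lem:doubling}, each hypothesis of Theorem \ref{thm:Jordan} implies the doubling property. So it suffices to prove the following result.

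\begin{prop}\label{prop:Jordan}
If $f$ has the doubling property, then $\partial\Delta$ is a Jordan curve.
\end{prop}

\begin{proof}
Fix a large level $k$ and put $S_k=\sum_{i\geqslant k}\sigma_i$. Let $N\geqslant k$. By Lemma \ref{lem:flat}(1), there exists $C_2$ such that for every real $x$, the curve $\Gamma^x(s)=\chi_N(x+\ii(C_2+s))$ is a ray. By Lemma \ref{lem:flat}(2), $|\chi_i'|\leqslant C\sigma_i$ on $\{\im\zeta\geqslant\kappa\}$. So by \eqref{equ:pieces}, the arc $\Gamma^x([0,s_k])$ has Euclidean diameter at most $CS_k$.

There exists $i\in[k,N]$ with $X_i(s_k)=A$. If $|x-x'|\leqslant s_k$, then $d_i(\Gamma^x(s_k),\Gamma^{x'}(s_k))\leqslant A$ by Lemma \ref{lem:levels}(2). Hence $\chi_N$ oscillates by at most $CS_k$ on every square
\[
[x,x+s_k]\times[C_2,C_2+s_k].
\]
Let $N\to\infty$, and use Lemma \ref{lem:levels}(3) and Lemma \ref{lem:flat}(6). We obtain $\varepsilon_k>0$ such that $\zeta\mapsto\psi(e^{2\pi\ii\zeta})$ oscillates by at most $CS_k$ on every square $(x,x+\varepsilon_k)\times(0,\varepsilon_k)$. By Proposition \ref{prop:sum}, $S_k\to0$. So $\psi$ extends continuously to $\overline\D$.

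The rest is classical. Suppose that $\psi(a)=\psi(b)$ with $|a|=|b|=1$. Applying the iterates of $f$, we get $\psi(aw)=\psi(bw)$ for a dense set of $w$ on the unit circle, and hence for all $w\in\overline\D$. Since $\psi$ is injective in $\D$, we have $a=b$. So $\partial\Delta$ is a Jordan curve.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rational}}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Replacing $f$ by $f^p$, we assume that the rotation domain is fixed. Since $\deg f\geqslant2$, this domain has other preimage components, and their iterated preimages accumulate at every point of $X$. In the case of a Siegel disk, we can therefore place $\infty$ outside its closure and apply Theorems \ref{thm:critical} and \ref{thm:Jordan}.

Let $H$ be a Herman ring with boundary component $X$. Choose an invariant curve in $H$, and let $\Omega$ be its complementary component containing $X$. The linearizing coordinate identifies $H\cap\Omega$ with an annulus $\{r<|\zeta|<1\}$, where $|\zeta|=r$ corresponds to the invariant curve. Glue $\D$ to $\Omega$ along this annulus. The result is a Riemann sphere, in which $\D$ becomes a domain $\Delta$ with $\partial\Delta=X$. As above, we can place $\infty$ outside $\overline\Delta$. The rotation of $\D$ and the map $f$ define a holomorphic map in a neighborhood of $\overline\Delta$. Its Siegel disk is exactly $\Delta$, because the iterates of $f$ are not normal at any point of $X$. By Theorem \ref{thm:critical}, $X$ contains a critical point if and only if $\theta\in\MH$. Near $X$, the new map is conformally conjugate to the rational map $f$. By Lemma \ref{lem:doubling}(2) and Proposition \ref{prop:Jordan}, $X$ is a Jordan curve.
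\end{proof}

\begin{thebibliography}{YZZ26}

\bibitem[Ahl73]{Ahl73}
L.~V. Ahlfors, \emph{Conformal invariants}, McGraw-Hill, New York, 1973.

\bibitem[BF18]{BF18}
A.~M. Benini and N.~Fagella, \emph{Singular values and bounded Siegel disks}, Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018), 249--265.

\bibitem[CE18]{CE18}
A.~Ch\'eritat and A.~L. Epstein, \emph{Bounded type Siegel disks of finite type maps with few singular values}, Sci. China Math. \textbf{61} (2018), 2139--2156.

\bibitem[Ch\'e11]{Che11}
A.~Ch\'eritat, \emph{Relatively compact Siegel disks with non-locally connected boundaries}, Math. Ann. \textbf{349} (2011), 529--542.

\bibitem[Che25]{Che25}
D.~Cheraghi, \emph{Topology of irrationally indifferent attractors}, arXiv:1706.02678.

\bibitem[CR16]{CR16}
A.~Ch\'eritat and P.~Roesch, \emph{Herman's condition and Siegel disks of bi-critical polynomials}, Comm. Math. Phys. \textbf{344} (2016), 397--426.

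\bibitem[DL22]{DL22}
D.~Dudko and M.~Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280, 2022.

\bibitem[DLL26]{DLL26}
D.~Dudko, W.~R. Lim, and M.~Lyubich, \emph{Rigidity of the attractor of neutral renormalization}, arXiv:2609.37383, 2026.

\bibitem[DLZ26]{DLZ26}
D.~Dudko, Y.~Luo, and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468, 2026.

\bibitem[Dou83]{Dou83}
A.~Douady, \emph{Syst\`emes dynamiques holomorphes}, Ast\'erisque \textbf{105--106} (1983), 39--63.

\bibitem[Dou87]{Dou87}
A.~Douady, \emph{Disques de Siegel et anneaux de Herman}, Ast\'erisque \textbf{152--153} (1987), 151--172.

\bibitem[Ghy84]{Ghy84}
\'E.~Ghys, \emph{Transformations holomorphes au voisinage d'une courbe de Jordan}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{298} (1984), 385--388.

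\bibitem[GS98]{GS98}
J.~Graczyk and S.~Smirnov, \emph{Collet, Eckmann and H\"older}, Invent. Math. \textbf{133} (1998), 69--96.

\bibitem[G\'S03]{GS03}
J.~Graczyk and G.~\'Swi\c{a}tek, \emph{Siegel disks with critical points in their boundaries}, Duke Math. J. \textbf{119} (2003), 189--196.

\bibitem[Her85]{Her85}
M.~R. Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. \textbf{99} (1985), 593--612.

\bibitem[PM97]{PM97}
R.~P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. \textbf{179} (1997), 243--294.

\bibitem[Prz98]{Prz98}
F.~Przytycki, \emph{Iterations of holomorphic Collet--Eckmann maps: conformal and invariant measures}, Trans. Amer. Math. Soc. \textbf{350} (1998), 717--742.

\bibitem[PZ04]{PZ04}
C.~L. Petersen and S.~Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. (2) \textbf{159} (2004), 1--52.

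\bibitem[SY25]{SY25}
M.~Shishikura and F.~Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, J. Eur. Math. Soc., DOI: 10.4171/JEMS/1481.

\bibitem[Yoc02]{Yoc02}
J.-C. Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, Dynamical systems and small divisors (Cetraro, 1998), Lecture Notes in Math., vol. 1784, Springer, 2002, pp.~125--173.

\bibitem[YZZ25]{YZZ25}
F.~Yang, G.~Zhang, and Y.~Zhang, \emph{Local connectivity of Julia sets of some transcendental entire functions with Siegel disks}, arXiv:2505.04944, 2025.

\bibitem[YZZ26]{YZZ26}
F.~Yang, G.~Zhang, and Y.~Zhang, \emph{A new premodel for bounded type Siegel disks of some transcendental entire functions}, arXiv:2611.22364, 2026.

\bibitem[Zak99]{Zak99}
S.~Zakeri, \emph{Dynamics of cubic Siegel polynomials}, Comm. Math. Phys. \textbf{206} (1999), 185--233.

\bibitem[Zak10]{Zak10}
S.~Zakeri, \emph{On Siegel disks of a class of entire maps}, Duke Math. J. \textbf{152} (2010), 481--532.

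\bibitem[Zha05]{Zha05}
G.~Zhang, \emph{On the dynamics of $e^{2\pi i\theta}\sin(z)$}, Illinois J. Math. \textbf{49} (2005), 1171--1179.

\bibitem[Zha11]{Zha11}
G.~Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. \textbf{185} (2011), 421--466.

\bibitem[Zha14]{Zha14}
G.~Zhang, \emph{Polynomial Siegel disks are typically Jordan domains}, arXiv:1208.1881v3, 2014.

\end{thebibliography}

\end{document}
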